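\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ah}{a_{\rm hom}}
\newcommand{\G}{\mathsf G}
\newcommand{\K}{\mathcal K}
\newcommand{\Co}{\mathcal C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Homogenization of free boundaries]{Optimal rates for the homogenization of free boundaries in nonlinear diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate at which the free boundary of the porous medium equation $\partial_tu=\dv(a(x/\e)\nabla u^m)$ converges to the homogenized one. For symmetric periodic coefficients, the arrival time of the front converges at the rate $\e$, locally uniformly outside the initial support. For non-symmetric coefficients the rate is $\e\log(1/\e)$. Both rates are attained. The estimates hold for every $m>1$, in every dimension, for measurable coefficients and for all bounded nonnegative data with compact support. Nothing is assumed about the homogenized front, so they remain valid when fronts collide and holes close. In random media with finite range of dependence, in dimension at least two, we obtain the rate $\e$ up to a power of the logarithm. The main tool is an approximate comparison principle between the oscillating and the homogenized equations, whose error decreases with the size of the solution.
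\end{abstract}

\maketitle

\section{Introduction and main results}

\emph{Homogenization} replaces an equation with rapidly oscillating coefficients by an effective equation. For linear equations in divergence form, the error made in this replacement is well understood, both in periodic media \cite{BLP,AL,Shen} and in random ones \cite{GO,GNO}. For nonlinear diffusion, Akagi and Oka \cite{AO1} studied
\[
\partial_tu_\e=\dv\bigl(a(\tfrac x\e,\tfrac t{\e^r})\nabla|u_\e|^{m-1}u_\e\bigr).
\]
They proved strong convergence in Lebesgue spaces along subsequences, identified the homogenized matrix for each $r>0$, and obtained corrector results. These results were extended in \cite{AO2,Oka}. Oscillating nonlinearities are treated in \cite{FS,Pat}.

When $m>1$, disturbances travel at finite speed, and the wetted region $\{u_\e>0\}$ is bounded by a \emph{free boundary}. Convergence in Lebesgue spaces does not locate this front. Moreover, the homogenized front is in general singular. Different parts of it collide, and when a hole closes its speed may blow up and the pressure may fail to be Lipschitz continuous \cite{AG}. A two-scale expansion is therefore not available where it is most needed.

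More is known for other free boundary problems. Rodrigues \cite{Rod} and Kim and Mellet \cite{KM1,KM2} proved convergence of free boundaries for Stefan and Hele-Shaw problems, and Kim \cite{Kim} obtained an algebraic rate for a problem with oscillating boundary velocity. For the obstacle problem, Aleksanyan and Kuusi \cite{AK} proved quantitative estimates, not intended to be optimal, and large-scale regularity near regular points. Abedin and Feldman \cite{AF} obtained a linear rate for a regularized free boundary when the obstacle oscillates and the limit is regular. Po\v z\'ar and Vu \cite{PV} list optimal rates for free boundaries among the open problems of the subject. We know of no earlier rate for the front of the porous medium equation with an oscillating diffusion matrix.

In this paper we find the optimal rate. Let $N\ge1$, $m>1$ and $\sigma:=1/(m-1)$. All matrix fields are measurable and satisfy, for some $\lambda\in(0,1]$,
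\begin{equation}\label{ell}
a\xi\cdot\xi\ge\lambda|\xi|^2,\qquad|a\xi|\le\lambda^{-1}|\xi|\qquad\text{for }\xi\in\R^N.
\end{equation}
Let $a_\e=a(\cdot/\e)$, let $\ah$ be the homogenized matrix, and put $L_\e=\dv(a_\e\nabla)$ and $L_0=\dv(\ah\nabla)$. We compare the solutions $u_\e$ and $u_0$ of
\begin{equation}\label{pme}
\partial_tu=Lu^m\ \text{ in }\R^N\times(0,\infty),\qquad u(\cdot,0)=u^0,
\end{equation}
for $L=L_\e$ and $L=L_0$, where
\begin{equation}\label{data}
0\le u^0\le K,\qquad\supp u^0\subset B_K.
\end{equation}
By the solution we mean the usual weak solution, given by the contraction semigroup in $L^1(\R^N)$; see \cite{Vaz}.

\begin{defi}[Arrival time]
For a solution $u$ of \eqref{pme}, set
\[
\tau(x)=\inf\{t>0\colon u(x,t)>0\},\qquad z(x,t)=\int_0^{t_+}u(x,t')^m\,dt'.
\]
We write $\tau_\e,z_\e$ and $\tau_0,z_0$ for the functions associated with $u_\e$ and $u_0$.
\end{defi}

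Positivity persists in time. Hence, for $t>0$, the conditions $u(x,t)>0$, $z(x,t)>0$ and $t>\tau(x)$ are equivalent.

\begin{thm}[Convergence of free boundaries]\label{T:main}
Let $a$ be $\Z^N$-periodic, and put
\[
\omega=\e\ \text{ if $a$ is symmetric},\qquad\omega=\e\log(1/\e)\ \text{ otherwise}.
\]
For all $K,T,d>0$ there exist $C,\e_0>0$, depending only on $N,m,\lambda,K,T,d$, with the following property. If $0<\e<\e_0$, $u^0$ satisfies \eqref{data} and $\dist(x,\supp u^0)\ge d$, then
\begin{equation}\label{main}
\bigl|\min\{\tau_\e(x),T\}-\min\{\tau_0(x),T\}\bigr|\le C\omega.
\end{equation}
Moreover, for $0\le t\le T$,
\begin{equation}\label{sand}
z_0(x,t-C\omega)-C\e^{2+\sigma}\le z_\e(x,t)\le z_0(x,t+C\omega)+C\e^{2+\sigma}.
\end{equation}
\end{thm}

If $u^0\not\equiv0$, then $\tau_0$ is locally bounded \cite{Vaz}. Thus $|\tau_\e-\tau_0|\le C\omega$ on every compact set disjoint from $\supp u^0$. Neither rate can be improved.

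\begin{thm}[Optimality]\label{T:opt}
Let $N\ge2$ and $m>1$. In each of the following assertions, $u^0$ is a Barenblatt profile for $L_0$ and $\e$ is any sufficiently small number.
\begin{itemize}
\item[(i)] There exist a symmetric periodic $a$ and a closed ball $B$ disjoint from $\supp u^0$ such that $\sup_B|\tau_\e-\tau_0|\ge\e$.
\item[(ii)] There exist a smooth non-symmetric periodic $a$, a point $x_*\notin\supp u^0$ and $c>0$ such that $\tau_\e(x_*)\le\tau_0(x_*)-c\,\e\log(1/\e)$.
\end{itemize}
\end{thm}

Periodicity is needed only to remove the logarithm. We say that a field $a_\e$ has \emph{correctors of size $\e$} in an open set $O$, relative to a constant matrix $\ah$, if there exist $\phi_k\in H^1_{\rm loc}(O)$ and skew-symmetric matrix fields $\Sigma_k$, $1\le k\le N$, such that
\begin{equation}\label{corr}
a_\e(e_k+\nabla\phi_k)=\ah e_k+\dv\Sigma_k,\qquad|\phi_k|+|\Sigma_k|\le\e\quad\text{in }O,
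\end{equation}
and if the same is true of the transposed matrices. Here $(\dv\Sigma)_i=\partial_j\Sigma_{ij}$.

\begin{thm}[General media]\label{T:gen}
There exists $R=R(N,m,\lambda,K,T,d)$ such that the conclusions of Theorem \ref{T:main} hold with $\omega=\e\log(1/\e)$ whenever $a_\e$ and $\ah$ satisfy \eqref{ell} and $a_\e$ has correctors of size $\e$ in $B_R$.
\end{thm}

\begin{cor}[Random media]\label{C:rand}
Let $N\ge2$, and let $a$ be a stationary random field with finite range of dependence. Then, almost surely, \eqref{main} holds for all sufficiently small $\e$ with $\omega=\e\log^{5/2}(1/\e)$.
\end{cor}

Finally, the pressure converges at the same rate, up to and across the front, wherever its limit is Lipschitz continuous. By \cite{CVW}, this is the case at all sufficiently large times.

\begin{cor}[Convergence of pressures]\label{C:pres}
In the setting of Theorem \ref{T:main}, suppose that $u_0^{m-1}$ is Lipschitz continuous near a compact subset $\K$ of $(\R^N\setminus\supp u^0)\times(0,\infty)$. Then $\sup_\K|u_\e^{m-1}-u_0^{m-1}|=O(\omega)$.
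\end{cor}

\begin{rmk}[Interpretation and scope]
(i) Away from $\supp u^0$, estimate \eqref{main} gives
\[
\{u_0(\cdot,t-C\omega)>0\}\subset\{u_\e(\cdot,t)>0\}\subset\{u_0(\cdot,t+C\omega)>0\},
\]
and the space-time free boundaries are locally at Hausdorff distance $O(\omega)$. We use arrival times because the front at a fixed time jumps when a hole closes, even for $u_0$.

(ii) The logarithm comes from a cubic form $\mathfrak b$ in the third-order cell problem, which vanishes for symmetric $a$. If $\mathfrak b\ne0$, every dyadic distance from the front between $\e$ and $1$ can shift the front by an amount of order $\e$.

(iii) If $a(y,s)=\kappa(s)a(y)$ with $\kappa$ positive, bounded and periodic, a change of the time variable gives \eqref{main} with $\omega+\e^r$ in place of $\omega$. General time-dependent coefficients, as in \cite{AO1}, are not covered, because our proof integrates the equation in time. We have not tried to optimize the power of the logarithm in Corollary \ref{C:rand}.
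\end{rmk}

The function $z$ solves the dual equation $\partial_tz=(Lz+u^0)^m$, the analogue of the obstacle formulation used in \cite{Rod,KM1,KM2}. It vanishes to order $2+\sigma$ at a regular front. Hence even the bound $|z_\e-z_0|\le C\e$ would locate the front only up to $\e^{1/(2+\sigma)}$. We prove instead an approximate comparison principle (Proposition \ref{P:acp}) whose error becomes smaller with the level of the solution. It allows us to trade an additive error for a small time delay, one dyadic level after another.

The difficulty is that a contact point of the two solutions may have an arbitrarily small scale of regularity. We overcome it by optimizing over a penalized family of averaged time delays, which yields a strict gain at whichever scale occurs. The underlying use of convexity goes back to Krylov \cite{Kr}, and penalization by inf-convolution is classical \cite{CC}. The elliptic estimates of Section \ref{S:ell} are variants of known ones \cite{AL,Shen,GNO}.

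\bigskip\noindent
{\bf Structure of the paper.} Section \ref{S:pre} collects facts on the equation for a single operator. Section \ref{S:ell} transfers nondegenerate solutions from one medium to the other. Section \ref{S:acp} contains the approximate comparison principle. Theorems \ref{T:main} and \ref{T:gen} and their corollaries are proved in Section \ref{S:pf}, and Theorem \ref{T:opt} in Section \ref{S:opt}.

\medskip\noindent
{\bf Notation.} We write $w=u^m$ and $\Delta_sf(x,t)=f(x,t+s)-f(x,t)$. Repeated indices are summed, and $\langle\cdot\rangle$ is the mean over a period. Positive constants $c,C$ may change from line to line. They never depend on $\e$.

\section{Preliminaries}\label{S:pre}

In this section $L$ is any operator in divergence form whose coefficients satisfy \eqref{ell}.

\subsection{Standard estimates}
We use the De Giorgi--Nash--Moser theory freely. Let $\G_Bf$ solve $-L\G_Bf=f$ in a ball $B$, with zero boundary values. For measurable $F\subset B_{r/2}$,
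\begin{equation}\label{green}
\G_{B_r}1\le Cr^2\ \text{ in }B_r,\qquad\G_{B_r}1_F\ge cr^{2-N}|F|\ \text{ in }B_{r/2}.
\end{equation}
The solution of \eqref{pme} satisfies $0\le u\le K$ and the B\'enilan--Crandall estimate \cite{BC}:
\begin{equation}\label{BC}
t\mapsto t^{1+\sigma}w(x,t)\ \text{ is nondecreasing}.
\end{equation}

We need two local results for nonnegative weak solutions, both valid for measurable coefficients \cite{DGV}. First, bounded solutions are H\"older continuous in the interior, with estimates depending only on $N,m,\lambda$ and the bound. Second, there are constants $c_H,C_H$ such that, if $u(x',t')>0$ and $s=(c_H/u(x',t'))^{m-1}\rho^2$, then
\begin{equation}\label{har0}
u(x',t')\le C_H\inf_{B_\rho(x')}u(\cdot,t'+s),
\end{equation}
provided that $u$ is a solution in $B_{4\rho}(x')\times(t'-16s,t'+16s)$. For solutions of \eqref{pme} this gives
\begin{equation}\label{har}
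u(x',t')^{m-1}\le C\Bigl(u(x,t)^{m-1}+\frac{|x-x'|^2}{t-t'}\Bigr)\qquad\text{for }0<t'<t\le2t'.
\end{equation}
Indeed, either the last term dominates the left-hand side, or \eqref{har0} applies with $\rho=2|x-x'|$ and $16s<t-t'$, and then we use \eqref{BC}.

The equation is invariant under scaling. If $\rho^2=sk^{1-1/m}$, we may measure $x,t,w,z$ in the units $\rho,s,k,ks$; this replaces $\e$ by $\e/\rho$. \emph{Rescaling by $\ell$} means the choice $\rho=s=\ell$, $k=\ell^{1+\sigma}$.

\subsection{The integrated equation}
For each $t$ we have $z(\cdot,t)\in H^1(\R^N)$ and $Lz=u-u^0$.

\begin{defi}[Potentials and supersolutions]
A \emph{potential} for $L$ in an open set $O$ is a function $Y=z+Y^0$, where $Y^0\in H^1_{\rm loc}(O)$ and $LY^0=u^0$ in $O$. Thus $LY=u$ and $Y_t=w$. A \emph{supersolution} for $L$ is a function $Z$, continuous up to the initial time, with continuous $Z_t\ge0$, such that $Z(\cdot,t)\in H^1_{\rm loc}$ and $LZ\le Z_t^{1/m}$ at every later time. Subsolutions are defined by the reverse inequality.
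\end{defi}

The function $z$ is always a supersolution, and it is a potential outside $\supp u^0$. Supersolutions are preserved by forward translations in time and by adding nondecreasing $C^1$ functions of time. Since $s\mapsto s^{1/m}$ is concave, they are also preserved by convex combinations.

\begin{lem}[Comparison]\label{L:comp}
Let $\mathcal U\subset\R^{N+1}$ be bounded and open, and consider only times $t\le t_*$. Let $V$ be continuous on $\overline{\mathcal U}$ and nonnegative on $\partial\mathcal U$. Suppose that in $\{V<0\}$ the derivative $V_t$ is continuous, $V(\cdot,t)\in H^1_{\rm loc}$, and $LV\le g$ for a continuous function $g$ which is negative wherever $V_t<0$. Then $V\ge0$. In particular, subsolutions and supersolutions obey the comparison principle.
\end{lem}

\begin{proof}
Otherwise, for small $\delta>0$, the function $V+\delta t$ attains its minimum at a point $(x,t)\in\mathcal U$ where $V<0$. There $V_t\le-\delta$, so $LV(\cdot,t)\le-c<0$ near $x$. This contradicts the elliptic strong minimum principle.
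\end{proof}

\begin{lem}[Time derivatives]\label{L:dt}
Let $D$ and $D_t$ be continuous in a cylinder $Q$, and let $bD_t-LD=f$, where $b\ge\Lambda^{-1}$ and $\|b\|_{C^\alpha(Q)}\le\Lambda$ for some $\alpha\in(0,1)$. If $|D|+|f|+|f_t|\le1$, then on each compact subset of $Q$ the function $D_t$ is bounded and H\"older continuous in $t$, with constants depending only on $N,\lambda,\Lambda,\alpha$ and the two sets.

In particular, if $u$ is a solution with $1/4\le w\le4$ in $Q$, then $w_t$ and $Lw=u_t$ are continuous and satisfy interior bounds of the same kind.
\end{lem}

\begin{proof}
We follow Wang's proof of the Schauder estimate \cite{Wang}. Fix $(x,t)$ and a small $\rho$. Put $\rho_j=2^{-j}\rho$, $Q_j=B_{\rho_j}(x)\times(t-\rho_j^2,t]$ and $S=1+\sup_{Q_0}|D_t|$. Let $H_j$ solve $b(x,t)\partial_tH_j-LH_j=f(\cdot,t)$ in $Q_j$, with the parabolic boundary values of $D$. The maximum principle gives $|D-H_j|\le CS\rho_j^{2+\alpha}$.

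Time differences of $H_j$ solve the homogeneous autonomous equation. Applying Nash's estimate to them repeatedly, as in \cite[\S5.3]{CC}, we obtain for $i=1,2$
\[
|\partial_t^iH_0|\le C\rho^{-2i}\ \text{ in }Q_1,\qquad|\partial_t^i(H_{j+1}-H_j)|\le CS\rho_j^{2+\alpha-2i}\ \text{ in }Q_{j+2}.
\]
Hence $\partial_tH_j(x,t)$ converges to a number $q$ with $|q|\le C\rho^{-2}+CS\rho^\alpha$. Taylor's formula for $H_j$ with $\rho_j^2$ comparable to $s$ gives
\[
|D(x,t-s)-D(x,t)+qs|\le C\rho^{-4}s^2+CSs^{1+\alpha/2}\qquad\text{for }0<s\le\rho^2/4.
\]
So $q=D_t(x,t)$. The usual absorption argument on nested cylinders now bounds $D_t$, and the last display gives its H\"older continuity in $t$.

For the last assertion take $D=h^{-1}\Delta_hY$, where $Y$ is a potential. Then $f=0$ and $b=\Delta_hu/\Delta_hw$, which is uniformly H\"older continuous. Let $h\to0$.
\end{proof}

\subsection{Finite speed of propagation}

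\begin{lem}[Dead cores]\label{L:core}
{\rm(i)} For each ball $B_r$ there exists a continuous $\varphi\in H^1_{\rm loc}(\R^N)$ such that $L\varphi\le\varphi^{1/m}$, $0\le\varphi\le c_1r^{2+2\sigma}$, $\varphi=0$ in $B_{r/2}$, and $\varphi=c_1r^{2+2\sigma}$ outside $B_r$.

{\rm(ii)} If $Lz=z_t^{1/m}$ and $0\le z\le cr^{2+2\sigma}s^{-\sigma}$ in $B_r\times(t_1,t_1+s]$, and $z(\cdot,t_1)=0$ in $B_r$, then $z=0$ in $B_{r/2}\times[t_1,t_1+s]$.
\end{lem}

\begin{proof}
Solve the monotone problem $L\varphi=\varphi_+^{1/m}$ in $B_r$ with boundary value $c_1r^{2+2\sigma}$, and extend $\varphi$ by this value. Only the vanishing in $B_{r/2}$ needs proof. Suppose that $\varphi\le S$ in a ball $B\subset B_r$ of radius $S^{(m-1)/(2m)}$. By \eqref{green}, the function $S-cS^{1/m}\G_B1$ is at least $S/2$ and is a supersolution of the same elliptic equation. Hence $\varphi\le(1-c')S$ at the center of $B$. Iterate this estimate. The radii form a geometric series, whose sum is less than $r/2$ if $c_1$ is small. This proves (i).

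For (ii), compare $z$ with $c\,s^{-\sigma}(1+(t-t_1)/s)\varphi$, which is a supersolution for small $c$.
\end{proof}

Since $z\le K^mt$, it follows that
\begin{equation}\label{fsp}
z(x,t)=0\qquad\text{if }\dist(x,\supp u^0)^2\ge Ct.
\end{equation}

\section{Transfer between the two media}\label{S:ell}

We treat two cases at once:
\begin{itemize}
\item[(G)] $a_\e$ has correctors of size $C\e$ in the region considered, and $\theta:=0$;
\item[(S)] $a_\e=a(\cdot/\e)$ with $a$ symmetric and periodic, and $\theta:=1/2$.
\end{itemize}

Periodic fields satisfy (G). To see this, let $\phi_k$ be the correctors of $a$, put $q_k=a(e_k+\nabla\phi_k)-\ah e_k$, and choose the usual flux correctors, which satisfy $\Delta\Sigma_{k,ij}=\partial_jq_{k,i}-\partial_iq_{k,j}$. For any such pair,
\begin{equation}\label{sup}
\|(\phi,\Sigma)\|_{L^\infty(B_1(x))}\le C\bigl(1+\|(\phi,\Sigma)\|_{L^2(B_4(x))}\bigr).
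\end{equation}
Indeed, De Giorgi's estimate bounds $\phi$ in $C^\alpha$. Caccioppoli's inequality then bounds $r^{1-\alpha-N}\int_{B_r}|q_k|$, so the local Riesz potential of order one of $|q_k|$ is bounded. This bounds $\Sigma$. Rescaling gives (G). In the periodic case we normalize $\langle\phi\rangle=0$.

From now on $\phi$ denotes the correctors of $a_\e$, and $X(x):=x+\phi(x)$. The map $X$ is continuous, and $L_\e X=0$. By Brouwer's theorem, every $\xi$ equals $X(x)$ for some $x$ with $|x-\xi|\le C\e$.

\subsection{First-order estimates}
Fix $q=N+1$.

\begin{lem}[First-order transfer]\label{L:first}
Assume {\rm(G)} in $B_1$.

{\rm(i)} For $f\in W^{2,q}(B_1)$, let $Sf$ solve $L_\e Sf=L_0f$ in $B_1$ with the boundary values of $f$. Then $\|Sf-f\|_{L^\infty(B_1)}\le C\e\|f\|_{W^{2,q}(B_1)}$.

{\rm(ii)} Put $\|f\|_*=\|f\|_{L^\infty(B_1)}+\|L_\e f\|_{L^\infty(B_1)}$. There exists a linear map $S'$ such that $L_0S'f=L_\e f$ in $B_{1/2}$ and
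\[
\|S'f-f\|_{L^\infty(B_{1/2})}\le C\e\|f\|_*,\qquad\|S'f\|_{W^{2,q}(B_{1/2})}\le C\|f\|_*.
\]
\end{lem}

\begin{proof}
By \eqref{corr} and skew-symmetry,
\begin{equation}\label{two}
L_\e(f+\phi_k\partial_kf)=L_0f+\dv\bigl((\phi_ka_\e-\Sigma_k)\nabla\partial_kf\bigr).
\end{equation}
The $L^\infty$ estimate for data in divergence form gives (i).

For (ii), let $g=L_\e f$ and $\zeta\in C_c^\infty(B_{3/4})$. Test the equation with $\zeta+\phi_k^*\partial_k\zeta$, where $\phi^*$ are the correctors of the transposed field. By the transposed version of \eqref{two} and Caccioppoli's inequality,
\[
\Bigl|\int(fL_0\zeta-g\zeta)\Bigr|\le C\e\|f\|_*\|\zeta\|_{H^2}\le C\e\|f\|_*\|L_0\zeta\|_{L^2}.
\]
Riesz's theorem provides $f_1\in L^2(B_{3/4})$, linear in $f$, with $L_0(f-f_1)=g$ and $\|f_1\|_{L^2}\le C\e\|f\|_*$. Put $S'f=f-f_1$. It is bounded in $W^{2,q}(B_{2/3})$ by $C\|f\|_*$. Apply (i) in $B_{2/3}$. The function $SS'f-f$ is $L_\e$-harmonic and has $L^2$ norm at most $C\e\|f\|_*$. It therefore satisfies the same bound in $L^\infty(B_{1/2})$, and (ii) follows.
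\end{proof}

\subsection{Higher-order correctors}
Let $a$ be periodic, and put $\Phi^0=1$. We recall the periodic functions $\Phi^n(y;\xi)$, $n=1,2,3$, which have zero mean in $y$ and are homogeneous polynomials of degree $n$ in $\xi$; see \cite{BLP}. With $q^n=a(\nabla_y\Phi^n+\xi\Phi^{n-1})$, they solve
\begin{gather*}
\dv_yq^1=0,\qquad\dv_yq^2+\xi\cdot q^1=\ah\xi\cdot\xi,\\
\dv_yq^3+\xi\cdot q^2=(\ah\xi\cdot\xi)\Phi^1+\mathfrak b(\xi),\qquad\mathfrak b(\xi):=\langle\xi\cdot q^2\rangle.
\end{gather*}
Put $f^\#=\sum_{n=0}^3\e^n\Phi^n(x/\e;\partial)f$. For every polynomial $P$ of degree at most three,
\begin{equation}\label{poly}
L_\e P^\#=(L_0P)\circ X+\e\,\mathfrak b(\partial)P.
\end{equation}
By De Giorgi's theorem and induction on $n$, the $\Phi^n$ are therefore continuous and bounded in terms of $N$ and $\lambda$. If $P$ is affine, then $P^\#=P\circ X$; we use this notation also in case (G).

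If $a$ is symmetric, then $\mathfrak b=0$. Indeed, testing the second equation with $\Phi^1$ gives $\langle\nabla\Phi^1\cdot q^2\rangle=\langle\Phi^1\xi\cdot q^1\rangle$. Hence
\[
\mathfrak b=\langle(\xi+\nabla\Phi^1)\cdot q^2\rangle-\langle\Phi^1\xi\cdot q^1\rangle=\langle q^1\cdot(\nabla\Phi^2+\xi\Phi^1)\rangle-\langle\Phi^1\xi\cdot q^1\rangle=0.
\]

\begin{lem}[Large-scale Schauder estimate]\label{L:sch}
Let $(n,\gamma)=(1,7/4)$ in case {\rm(G)}, or $(n,\gamma)=(3,7/2)$ in case {\rm(S)}. Suppose that $|f|\le1$ in $B_1$ and $|L_\e f|\le r^{\gamma-2}$ in $B_r$ for all $r\in[\e,1]$. Then there exists an $L_0$-harmonic polynomial $P$ of degree at most $n$, with coefficients bounded by $C$, such that $|f-P^\#|\le Cr^\gamma$ in $B_r$ for all $r\in[\e,1]$.
\end{lem}

\begin{proof}
Let $r_j=\delta^j$. We construct $L_0$-harmonic polynomials $P_j$ such that $f_j=f-\sum_{i<j}P_i^\#$ satisfies $|f_j|\le Ar_j^\gamma$ in $B_{r_j}$. Note that $L_\e P_j^\#=0$.

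By Lemma \ref{L:first}(ii), $f_j$ differs in $B_{r_j/2}$ from an $L_0$-harmonic function by at most $C(A\e/r_j+1)r_j^\gamma$. Let $P_j$ be the Taylor polynomial of that function. Then $|P_j|\le CAr_j^\gamma$ in $B_{r_j}$, and
\[
|f_{j+1}|\le C\bigl(A\delta^{n+1}+A\e/r_j+1\bigr)r_j^\gamma\qquad\text{in }B_{r_{j+1}}.
\]
Choose $\delta$ small and then $A$ large. The induction continues as long as $r_j\ge C\e$. Since $\gamma>n$, the sum of the $P_j$ has the required properties.
\end{proof}

\begin{lem}[Second-order transfer]\label{L:second}
Assume {\rm(S)}, and let $\e$ be small. For $f\in C^4(\overline{B_1})$, let $\tilde Sf$ solve $L_\e\tilde Sf=(L_0f)\circ X$ in $B_{1/2}$ with the boundary values of $f^\#$. Then $|\tilde Sf-f\circ X|\le C\e^2\|f\|_{C^4}$ in $B_{1/2}$.
\end{lem}

\begin{proof}
Let $\|f\|_{C^4}=1$. Since $|f^\#-f\circ X|\le C\e^2$, it suffices, changing the sign of $f$ if necessary, to show that $\tilde Sf-f^\#-A\e^2\G_{B_1}1\le0$ for large $A$. Suppose that this function has a positive maximum at $x_0\in B_{1/2}$. Let $P$ be the cubic Taylor polynomial of $f$ at $x_0$, let $B=B_\e(x_0)$, and put
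\[
V=\tilde Sf-P^\#-A\e^2\G_{B_1}1+\tfrac12A\e^2\G_B1.
\]
In $B$ we have $|f^\#-P^\#|\le C\e^4$ and $|(L_0f-L_0P)\circ X|\le C\e^2$. By \eqref{poly}, $L_\e V\ge0$ in $B\cap B_{1/2}$ for large $A$. By \eqref{green}, $V\le V(x_0)+C\e^4-cA\e^4$ on $\partial B\cap B_{1/2}$, and $V<0<V(x_0)$ on $\overline B\cap\partial B_{1/2}$. For large $A$ this contradicts the maximum principle.
\end{proof}

\subsection{Transfer of potentials}
From now on $(L,L')$ is either $(L_\e,L_0)$ or $(L_0,L_\e)$. We associate the map $\mathrm{id}$ with $L_\e$ and the map $X$ with $L_0$, and denote by $J,J'$ the maps associated with $L,L'$. For functions $Y$ and $Z$ belonging to the media $L$ and $L'$, respectively, we write
\[
Y^\flat(x,t)=Y(Jx,t),\qquad Z^\flat(x,t)=Z(J'x,t).
\]
A function is \emph{$L_0$-affine} if it is affine, and \emph{$L_\e$-affine} if it is $P\circ X$ with $P$ affine. Consider the following hypothesis, with $r_0\in(0,1)$ and $M\ge1$.
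\begin{itemize}
\item[(N)] After a translation, $Y$ is a potential for $L$ in $B_{r_0}\times(-100-r_0,r_0)$, and $1/4\le w\le2$ there. At some time in $[-100,0]$, $Y$ differs in $B_{r_0}$ by at most $M$ from an $L$-affine function.
\end{itemize}

\begin{prop}[Transfer of potentials]\label{P:tr}
Assume {\rm(N)}. There exist $r_1,\e_0,C$, depending only on $N,m,\lambda,r_0$, such that for $\e\le\e_0$ there is a function $\hat Y$ on $B_{r_1}\times[-100,0]$, belonging to the medium $L'$, for which $\hat Y$ and $\hat Y_t$ are continuous and
\[
1/8\le\hat Y_t\le4,\qquad|\hat Y^\flat-Y^\flat|\le CM\e^{1+\theta},\qquad|L'\hat Y-\hat Y_t^{1/m}|\le CM\e^{1+\theta}.
\]
\end{prop}

\begin{proof}
Let $P_0$ be the affine function given by (N). We shrink the ball a finite number of times.

Suppose first that $L=L_0$. Then $u$ is smooth, $\|w\|_{C^4}\le C$ and $\|Y-P_0\|_{C^4}\le CM$. Put $\hat Y=P_0\circ X+S(Y-P_0)$ in case (G), and use $\tilde S$ instead of $S$ in case (S). Then $\hat Y_t=Sw$ or $\tilde Sw$, and the assertions follow from Lemmas \ref{L:first}(i) and \ref{L:second}.

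Now let $L=L_\e$. By Lemma \ref{L:dt}, $t\mapsto Y-P_0\circ X$ is of class $C^1$ for the norm $\|\cdot\|_*$. It is bounded by $CM$, and its derivative $w$ is bounded by $C$. In case (G) put $\hat Y=P_0+S'(Y-P_0\circ X)$ and use Lemma \ref{L:first}(ii).

In case (S), choose $\varrho\in C_c^\infty(\R^N)$ whose Fourier transform is $1+O(|\xi|^4)$ at the origin and vanishes to fourth order on $2\pi\Z^N\setminus\{0\}$. One may take the fourfold convolution of $1_{(0,1)^N}$, convolved with a test function having suitable moments. With $\varrho_\e=\e^{-N}\varrho(\cdot/\e)$, we have $\varrho_\e*P^\#=P$ for all polynomials of degree at most three. Put $\hat Y=\varrho_\e*Y$.

Fix $(x,t)$. Lemma \ref{L:sch} with $n=1$ gives an affine $P_1$ with bounded coefficients such that $|w-P_1\circ X|\le Cr^{7/4}$ in $B_r(x)$ for $r\ge\e$. In particular, $|w-w(x,t)|\le Cr$ there. Taylor's formula for $w^{1/m}$ gives an affine $P_2$ with $|u-P_2\circ X|\le Cr^{7/4}$ in $B_r(x)$. Take a cubic $P_3$ with $L_0P_3=P_2$, and apply Lemma \ref{L:sch} with $n=3$ to $Y-P_0\circ X-P_3^\#$. We obtain a cubic $P$, with coefficients bounded by $CM$, such that
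\[
L_0P=P_2,\qquad|Y-P_0\circ X-P^\#|\le CM\e^{7/2}\quad\text{in }B_{C\e}(x).
\]
Convolving and evaluating at $(X(x),t)$, we find
\[
\hat Y=Y(x,t)+O(M\e^2),\quad L_0\hat Y=u(x,t)+O(M\e^{3/2}),\quad\hat Y_t=w(x,t)+O(\e^{7/4}).
\]
Every point of a smaller ball has the form $X(x)$, so the proof is complete.
\end{proof}

\section{An approximate comparison principle}\label{S:acp}

We first show that a supersolution in one medium cannot touch a nondegenerate potential in the other medium after having been separated from it.

\begin{lem}[Contact points]\label{L:touch}
Assume {\rm(N)}. Let $G$ be a supersolution for $L'$ such that $G^\flat\ge Y^\flat$ in $B_{r_0}\times[-100,0]$, with equality at $(0,0)$. Let $I_1,I_2\subset[-100,0]$ be closed intervals of length at least $r_0$, and let $g>0$. Suppose that for each $x\in B_{r_0}$ the inequality $G^\flat-Y^\flat\ge g$ holds on $\{x\}\times I_1$ or on $\{x\}\times I_2$. Then $g\le CM\e^{1+\theta}$ for $\e\le\e_0$, where $C$ and $\e_0$ depend only on $N,m,\lambda,r_0$.
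\end{lem}

\begin{proof}
Put $\xi_0=J'0$ and $e=M\e^{1+\theta}$. Let $B\supset B'\supset B''$ be the balls with center $\xi_0$ and radii $r,r/2,r/4$, where $r$ is small and $\e\ll r$. Every point of $B$ is $J'x$ for some $x\in B_{2r}$. By Proposition \ref{P:tr} and the concavity of $s^{1/m}$, the function $D=G-\hat Y+Ce(t+101)$ satisfies
\[
D\ge0,\qquad L'D\le bD_t\quad\text{in }B\times[-100,0],\qquad D(\xi_0,0)\le Ce,
\]
where $b=m^{-1}\hat Y_t^{1/m-1}\in[c,C]$. Moreover, $D\ge g$ on $F\times[t_2,t_3]$, where $[t_2,t_3]$ is one of the two intervals, $F\subset B'$ and $|F|\ge|B'|/2$.

Use the Green operators of $L'$ to define $\varphi=r^{-2}\G_B1_F$ and $\varphi_0=r^{-2}\G_B1$. By \eqref{green}, $\varphi\le\varphi_0\le C_1$ in $B$ and $\varphi\ge c_1$ in $B'$, with constants independent of $r$. Put
\[
H=\frac g{C_1}\Bigl(\frac{t-t_2}{t_3-t_2}\,\varphi-\frac{c_1}{2C_1}\,\varphi_0\Bigr)\le g.
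\]
The open set $\{D<H\}$ does not meet $F\times[t_2,t_3]$. On this set, $L'H=gc_1/(2C_1^2r^2)\ge bH_t$, once $r$ is fixed small enough. Lemma \ref{L:comp} gives $D\ge H$. Hence $D(\cdot,t_3)\ge cg$ in $B'$.

Next, $\varphi_1=r^{-2}\G_{B'}1_{B''}$ satisfies $L'\varphi_1\ge-C\varphi_1$. Comparing $D$ with $cg\exp(-C(t-t_3))\varphi_1$ in $B'\times[t_3,0]$, we obtain $D(\xi_0,0)\ge cg$.
\end{proof}

The next proposition is the main step. It assumes no lower bound on $w$.

\begin{prop}[Approximate comparison]\label{P:acp}
Let $M\ge1$. There exist $C,\e_0$, depending only on $N,m,\lambda,M$, such that the following holds for $\e\le\e_0$. Assume {\rm(G)} or {\rm(S)} in an open set $O$, and let $\K\subset O$ be compact with $X(\K)\subset O$. Let $Y$ be a potential for $L$ in $O$, and let $Z$ be a supersolution for $L'$ in $O\times(0,\infty)$. Suppose that
\[
\mathcal E=\{(x,t)\in\K\times[0,\infty)\colon Y^\flat(x,t)>Z^\flat(x,t)\}
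\]
is bounded, and that every $(x,t)\in\mathcal E$ satisfies:
\begin{itemize}
\item[(a)] $t>0$ and $B_2(x)\subset\K$;
\item[(b)] $t\le1$ or $w(Jx,t-1)=0$;
\item[(c)] $|Y|+w\le M$ on $\{(x',t')\colon|x'-Jx|^2\le t-t'\le1\}$, where $Y$ and $u$ are extended to negative times by their initial values.
\end{itemize}
Then $Y^\flat\le Z^\flat+C\e^{1+\theta}$ in $\K\times[0,\infty)$.
\end{prop}

\begin{proof}
Adding to $Z$ a function $(t-T)_+^2$ that vanishes on $\mathcal E$, we may assume that $Z\to\infty$ uniformly on compact sets as $t\to\infty$. Put
\[
\eta=A\e^{1+\theta},\qquad\beta=\frac{m-1}{8m},\qquad\nu=\frac\beta{1-\beta}.
\]
The number $A\ge1$ will be chosen last, and no other constant depends on it.

\emph{Step 1: a family of supersolutions.} Define
\[
\psi(h)=\frac{2M}\nu\,\eta^{1+\nu}(h+\eta)^{-\nu},\qquad p(t)=\eta\int_0^ts^{\beta-1}e^{-s}\,ds.
\]
Let $\mathbb G=\{1.01^j\colon j\in\Z\}$. Let $\mathcal I$ be the finite set of pairs $i=(\kappa_i,s_i)\in\mathbb G^2$ such that
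\[
s_i\le11,\qquad c_*\eta^{1+\nu}\le\kappa_i\le2Ms_i.
\]
The small constant $c_*$ is fixed in Step 5 and affects no other constant. Put $\pi_i=\min\{\eta\kappa_i^{\beta-1},1/100\}$. Summing two geometric series gives $\sum_i\pi_i\kappa_i\le C\eta$. For $h\ge0$ and $\mathcal S\subset\mathcal I$, define
\[
Z^{h,\mathcal S}=\Bigl(\prod_{i\in\mathcal S}(1+\pi_i\Delta_{s_i})\Bigr)Z(\cdot,\cdot+h)+\sum_{i\notin\mathcal S}\pi_i\kappa_i+\psi(h)+p(t).
\]
Each factor $1+\pi_i\Delta_{s_i}$ is an average of two forward translations. Hence $Z^{h,\mathcal S}-p$ is a supersolution, and $Z^{h,\mathcal S}\ge Z(\cdot,\cdot+h)$. Also $Z^{0,\emptyset}\le Z+C\eta$.

It suffices to prove that $Y^\flat\le(Z^{h,\mathcal S})^\flat$ for all $h$ and $\mathcal S$. Suppose not. Then $Y^\flat-(Z^{h,\mathcal S})^\flat$ attains a positive maximum $\mu$ at some $(x_0,t_0,h_0,\mathcal S_0)$, and $(x_0,t_0)\in\mathcal E$. Put $G=Z^{h_0,\mathcal S_0}+\mu$. Then $G^\flat\ge Y^\flat$, with equality at $(x_0,t_0)$. Write $Y(t)$ and $w(t)$ for the values at $(Jx_0,t)$, and put $k=w(t_0)\le M$.

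\emph{Step 2: the scale of the contact point.} Varying $t$ and $h$ with $t+h$ fixed, we get
\begin{equation}\label{vary}
Y(t_0+r)-Y(t_0)\le\psi(h_0-r)-\psi(h_0)+p(t_0+r)-p(t_0)
\end{equation}
for $-t_0\le r\le h_0$. Thus $k\ge-\psi'(h_0)+p'(t_0)$. Put $H=h_0+\eta$. Since $-\psi'(h_0)=2M(\eta/H)^{1+\nu}$ and $k\le M$, we have $h_0\ge cH>0$. Consequently
\begin{equation}\label{slope}
k=2M(\eta/H)^{1+\nu}+p'(t_0)>0.
\end{equation}
As $p$ is concave, the right-hand side of \eqref{vary} is at most $kr+Ckr^2/H$ for $|r|\le cH$ and $r\ge-t_0$.

By \eqref{BC} we can fix $c_0\in(0,1/400)$ such that
\begin{equation}\label{mono}
w(t)\le1.01\,w(t')\qquad\text{for }(1-200c_0)t_0\le t\le t'\le(1+200c_0)t_0.
\end{equation}
Let $s_*$ be the largest $s\le c_0t_0$ such that
\[
w\le3k/2\ \text{ on }[t_0,t_0+s],\qquad w\ge k/2\ \text{ on }[t_0-100s,t_0].
\]
By (b), $s_*\le1$. If $0<r\le c\min\{H,t_0\}$, then $Y(t_0+r)-Y(t_0)\le1.01kr$ and $Y(t_0)-Y(t_0-r)\ge0.99kr$. With \eqref{mono}, this gives $0.9k\le w\le1.2k$ for $|t-t_0|\le r/10$. Hence $s_*\ge c\min\{H,t_0\}$, and in particular $\min\{H,t_0\}\le C$.

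If $H\le t_0$, then \eqref{slope} gives $kH\ge c\eta^{1+\nu}$. If $t_0\le H$, it gives $k\ge c\eta t_0^{\beta-1}$, so that $(kt_0)^{1-\beta}\ge M^{-\beta}kt_0^{1-\beta}\ge c\eta$. Since $(1+\nu)(1-\beta)=1$, in both cases
\begin{equation}\label{lower}
ks_*\ge c\eta^{1+\nu},\qquad\text{that is,}\qquad ks_*\ge c\eta(ks_*)^\beta.
\end{equation}
Define $\rho$ by $\rho^2=s_*k^{1-1/m}$. Then $cks_*\le\rho^2\le M$. Because $(1+\theta)(1+\nu)<2$, \eqref{lower} gives $\rho^2\ge cA\e^2$. So $\e/\rho$ is small when $A$ is large.

\emph{Step 3: the error at this scale.} By \eqref{har}, $w\le Ck$ in $B_\rho(Jx_0)\times[t_0-101s_*,t_0+s_*/2]$. Measure $x,t,w,Y$ in the units $\rho,s_*,k,ks_*$, with origin $(x_0,t_0)$. Then $w$ is uniformly H\"older continuous. Hence the bounds on $w$ in (N) hold for a small constant $r_0$.

To verify the rest of (N), we return to the original units. Let $r_j=2^{-j}$, and let $n$ be the first index with $r_n\le\rho/\sqrt M$. Thus $\e\le r_n$ and $r_n^2\le s_*$. Write
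\[
Y(\cdot,t_0-r_n^2)=\sum_{j=0}^nf_j,\qquad f_0=Y(\cdot,t_0-1),\quad f_j=Y(\cdot,t_0-r_j^2)-Y(\cdot,t_0-r_{j-1}^2).
\]
By (c), $|f_j|\le Cr_j^2$ and $|Lf_j|\le C$ in $B_{r_j}(Jx_0)$. We use Lemma \ref{L:sch} with degree one if $L=L_\e$, and the classical estimate if $L=L_0$. It follows that $f_j$ differs in $B_{r_n}(Jx_0)$ from an $L$-affine function by at most $Cr_j^2(r_n/r_j)^{7/4}$. The sum of these errors is at most $C\rho^{7/4}$. After decreasing $r_0$, hypothesis (N) therefore holds in the new units, with $C\rho^{7/4}/(ks_*)\ge1$ in the role of its constant $M$.

Thus any gap $g$ to which Lemma \ref{L:touch} applies satisfies, in the original units,
\begin{equation}\label{err}
g\le C\rho^{7/4}(\e/\rho)^{1+\theta}\le C\e^{1+\theta}\rho^{1/4}\le C\e^{1+\theta}(ks_*)^\beta.
\end{equation}
We shall produce such a gap with
\begin{equation}\label{gain}
g\ge c\eta(ks_*)^\beta.
\end{equation}
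For large $A$ this is a contradiction.

\emph{Step 4: the case $s_*=c_0t_0$ or $p'(t_0)\ge k/20$.} Here $s_*p'(t_0)\ge c\eta(ks_*)^\beta$. In the first alternative this follows from $t_0\le1/c_0$ and $k\le M$, and in the second from \eqref{lower}. The supersolution $G-p+p(t_0)$ lies above $Y$ for $t\le t_0$ and touches it at $(x_0,t_0)$, in the sense of $\flat$. By the concavity of $p$, the gap is at least $s_*p'(t_0)$ on $I_1=I_2=[t_0-2s_*,t_0-s_*]$. This gives \eqref{gain}.

\emph{Step 5: the remaining case.} Now $p'(t_0)<k/20$, and either $w(t_0+s_*)=3k/2$ or $w(t_1)=k/2$, where $t_1=t_0-100s_*$. We claim that there is $i=(\kappa,s)\in\mathcal I$, with $cs_*\le s\le11s_*$ and $\kappa$ comparable to $ks$, such that
\begin{gather}
\Delta_sY(t_0)\ge\kappa+ks/10,\label{now}\\
w^\flat\le\min\{\kappa/s-k/10,\ 1.05k\}\quad\text{in }B_{r_0\rho}(x_0)\times[t_1,t_1+2s].\label{past}
\end{gather}
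Here $r_0$ may be decreased by a constant factor.

If $w(t_0+s_*)=3k/2$, take $s\in\mathbb G\cap[10s_*,11s_*]$. By \eqref{mono}, $\Delta_sY(t_0)\ge1.3ks$ and $w\le1.01k$ on $[t_1,t_0]$. By H\"older continuity, $w^\flat\le1.05k$ on the set in \eqref{past}. Take $\kappa\in\mathbb G\cap[1.15ks,1.2ks]$.

If $w(t_1)=k/2$, H\"older continuity provides $s\in\mathbb G\cap[cs_*,s_*]$ such that $w^\flat\le0.65k$ on the set in \eqref{past}. By \eqref{mono}, $\Delta_sY(t_0)\ge0.99ks$. Take $\kappa\in\mathbb G\cap[0.75ks,0.8ks]$.

By \eqref{lower}, $(\kappa,s)\in\mathcal I$ if $c_*$ is small. This proves the claim.

Put $\pi=\pi_i$. Consider the two members of our family with $h=h_0$ and $\mathcal S=\mathcal S_0\setminus\{i\}$ or $\mathcal S=\mathcal S_0\cup\{i\}$. After adding $\mu$ and applying $\flat$, they have the form
\[
G_1=f+\pi\kappa+p,\qquad G_2=f+\pi\Delta_sf+p
\]
with the same function $f$. Both lie above $Y^\flat$, and one of them is $G^\flat$. If $G^\flat=G_2$, then $G_2\le G_1$ at $(x_0,t_0)$, so $\Delta_sf\le\kappa$ there. Hence
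\[
\Delta_sY(t_0)\le G_1(x_0,t_0+s)-G_2(x_0,t_0)=(1-\pi)\Delta_sf+\pi\kappa+\Delta_sp\le\kappa+ks/20,
\]
contrary to \eqref{now}. Therefore $G^\flat=G_1$.

Put $D=G_1-Y^\flat\ge0$. Since $G_2\ge Y^\flat$ and $p$ is increasing,
\[
D\ge\pi(\kappa-\Delta_sf)\ge\pi(\kappa-\Delta_sY^\flat-\Delta_sD).
\]
By \eqref{past}, for $x\in B_{r_0\rho}(x_0)$ and $t\in I_1:=[t_1,t_1+s/100]$,
\[
(1-\pi)D(x,t)+\pi D(x,t+s)\ge\pi ks/10.
\]
Put $g=\pi ks/20$ and fix $x$. Either $D\ge g$ on $\{x\}\times I_1$, or $D(x,t+s)\ge ks/20$ for some $t\in I_1$. In the latter case we use that $G$ is nondecreasing in time and $w^\flat\le1.05k$. It follows that $D\ge ks/50\ge g$ on $\{x\}\times I_2$, where $I_2=[t_1+1.01s,t_1+1.02s]$.

So Lemma \ref{L:touch} applies with this $g$, after a last decrease of $r_0$. By the definition of $\pi_i$ and \eqref{lower}, $g$ satisfies \eqref{gain}. This completes the proof.
\end{proof}

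\section{Proof of main results}\label{S:pf}

We assume (G) or (S), and put $\omega=\e\log(1/\e)$ or $\omega=\e$ accordingly. Constants may now depend on $K,T,d$. By \eqref{fsp}, everything takes place in a ball whose radius depends only on $N,m,\lambda,K,T,d$, and correctors are needed only there. We denote by $z$ and $z'$ the functions belonging to $L$ and $L'$.

\subsection{A global estimate}

\begin{lem}[Uniform convergence of $z_\e$]\label{L:glob}
For each $T$, we have $|z_\e-z_0|\le C\e$ in $\R^N\times[0,T]$.
\end{lem}

\begin{proof}
Rescale so that $T\le1/2$. By \eqref{fsp}, $z_\e$ and $z_0$ vanish outside some ball $B_R\supset\supp u^0$ for $t\le1$. Let $Y_0^0$ solve $L_0Y_0^0=u^0$ in $O=B_{R+4}$ with zero boundary values, and put $Y_\e^0=SY_0^0$. By Lemma \ref{L:first}(i), $|Y_\e^0-Y_0^0\circ X|\le C\e$ in $\K=\overline{B_{R+3}}$.

Let $Y,Y'$ be the resulting potentials for $L,L'$, and put $Z=Y'+C\e+C(t-T)_+^2$. For large $C$, we have $\mathcal E\subset B_{R+1}\times(0,1)$. Hence Proposition \ref{P:acp} applies, for both choices of $(L,L')$. It gives $|z_\e-z_0\circ X|\le C\e$ for $t\le T$. Finally, $z_0$ is Lipschitz continuous in $x$, since $z_0$ and $L_0z_0$ are bounded.
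\end{proof}

\subsection{Localization and cones}
Fix $x_*$ with $\dist(x_*,\supp u^0)\ge10d$, and write $B^j=B_{jd}(x_*)$. By \eqref{fsp} there is $t_1>0$ such that $z_\e=z_0=0$ in $B^9\times[0,t_1]$. Hence \eqref{BC} gives, in both media,
\begin{equation}\label{BCloc}
w(x,t')\le Cw(x,t)\qquad\text{for }x\in B^9,\ 0<t'\le t\le T+3.
\end{equation}

\begin{lem}[Localization]\label{L:loc}
There exists a supersolution $\Upsilon\ge0$ for $L'$ in $B^9\times(0,\infty)$ such that $\Upsilon=0$ in $B^1\times[0,T]$ and $\Upsilon\ge c$ outside $B^3$. If $L'=L_0$, then also $|\nabla\Upsilon|\le C\Upsilon_t$ for $t\le T+2$. For $0\le\pi<1$, the function
\begin{equation}\label{locsup}
z'\bigl(x,(1-\pi)^{1-m}t\bigr)+\pi\Upsilon(x,t)
\end{equation}
is again a supersolution.
\end{lem}

\begin{proof}
Let $\varphi$ be given by Lemma \ref{L:core} for the ball $B^2$. Put
\[
\Upsilon_1=c(2-e^{-t})\varphi\ \text{ if }L'=L_\e,\qquad\Upsilon_1=c\bigl(|x-x_*|-d-de^{-t}\bigr)_+^{2+\sigma}\ \text{ if }L'=L_0.
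\]
For small $c$, this is a supersolution for $t\le T+2$, and $L'\Upsilon_1\le C$ at all times. Take $\Upsilon=\Upsilon_1+C(t-T)_+^2$ with $C$ large. The last assertion follows from the inequality $(r+\pi s)^m\le(1-\pi)^{1-m}r^m+\pi s^m$ for $r,s\ge0$.
\end{proof}

For $\gamma>0$ define the backward cone
\[
\Co(x,t)=\{(x',t')\colon0\le t'\le t,\ |x'-x|\le\gamma(t-t')\}.
\]
Part (i) of the next lemma is a monotonicity property of the type studied in \cite{CVW,LWZ}. We include a short proof of the version that we need.

\begin{lem}[Cones]\label{L:cone}
There exists $\gamma>0$, with $\gamma(T+3)\le d/2$, such that the following holds.
\begin{itemize}
\item[(i)] $\gamma|\nabla z_0|\le\partial_tz_0$ in $B^8\times(0,T+3]$. If $L'=L_0$, then also $\gamma|\nabla\Upsilon|\le\Upsilon_t$ for $t\le T+2$.
\end{itemize}
Moreover, let $z\in\{z_\e,z_0\}$, $x\in B^6$, $t\le T+2$ and $\ell>0$.
\begin{itemize}
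\item[(ii)] If $z\le\ell^{2+\sigma}$ in $\Co(x,t)$, then $z=0$ in $\Co(x,t-C\ell)$.
\item[(iii)] If $w(x,t)\le\ell^{1+\sigma}$ and $z\le z(x,t)+\ell^{2+\sigma}$ in $\Co(x,t-\ell)$, then $z(x,t)\le C\ell^{2+\sigma}$ and $z=0$ in $\Co(x,t-C\ell)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Fix $x\in B^8$, and let $e$ be a small vector. We have $z_0(\cdot+e,\cdot)\le z_0+C|e|$ for $t\le T+3$. Use Lemma \ref{L:loc} with $(x,d/10,T+3)$ in place of $(x_*,d,T)$. If $\pi=C'|e|$ with $C'$ large, then \eqref{locsup} lies above $z_0(\cdot+e,\cdot)$ on the parabolic boundary of $B_{d/2}(x)\times(0,T+3]$. By comparison, $z_0(x+e,t)\le z_0(x,(1+C|e|)t)$. Letting $e\to0$ gives (i).

(ii) Let $r=A\ell$ and $s=r/\gamma$. For large $A$ we have $\ell^{2+\sigma}\le cr^{2+2\sigma}s^{-\sigma}$. By Lemma \ref{L:core}(ii) and induction on $n$, $z(\cdot,ns)$ vanishes in the closed ball with center $x$ and radius $\gamma(t-ns)-r$, as long as this radius is nonnegative. Hence $z(x,t-2s)=0$. Apply this to the cones contained in $\Co(x,t)$.

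(iii) Define $\ell_1\ge\ell$ by $\ell_1^{2+\sigma}=z(x,t)+\ell^{2+\sigma}$. By (ii), $z=0$ in $\Co(x,t-C\ell_1)$. By \eqref{BCloc}, $z(x,t)\le C\ell_1\ell^{1+\sigma}$. Thus $\ell_1\le C\ell$.
\end{proof}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:gen}}
Since $T$ and $d$ are arbitrary, it suffices to prove the assertions at $x_*$, with $T-2$ in place of $T$. Let $\K=\overline{B^5}$ and $O=B^8$. Put
\[
Z_0=z'\bigl(x,(1-\pi)^{1-m}t\bigr)+\pi\Upsilon+C(t-T)_+^2,\qquad\pi=C\e,
\]
with large constants. This is a supersolution. By Lemma \ref{L:glob}, $z^\flat\le Z_0^\flat+\delta_0$ in $\K\times[0,\infty)$, where $\delta_0=C\e$. Moreover,
\begin{equation}\label{outside}
z^\flat\le Z_0^\flat\qquad\text{outside }B^4\times(t_1,T+1).
\end{equation}

\emph{Step 1: trading errors for delays.} Let $\ell_n=2^{-n}\ell_0$ with $\ell_0$ small. Define $H_0=0$ and
\[
h_n=C_2\delta_n\ell_n^{-1-\sigma},\qquad H_{n+1}=H_n+h_n,\qquad\delta_{n+1}=C_3\e^{1+\theta}\ell_n^{1+\sigma-\theta},
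\]
as long as $\ell_n\ge A\e$. We choose $C_2$, $\ell_0$ and $C_3$ below, and then take $A$ large and $\e$ small. In particular, we may assume that $\delta_n\le\ell_n^{2+\sigma}$ whenever $\ell_n\ge A\e$. Also,
\begin{equation}\label{total}
\sum_nh_n\le C\e+C\e\sum_{\ell_n\ge A\e}(\e/\ell_n)^\theta\le C\omega\le1.
\end{equation}
Put $Z_n=Z_0(\cdot,\cdot+H_n)$. We claim that
\begin{equation}\label{ind}
z^\flat\le Z_n^\flat+\delta_n\qquad\text{in }\K\times[0,\infty).
\end{equation}

Assume \eqref{ind} for some $n$ with $\ell:=\ell_n\ge A\e$. Let $(x,t)$ be a point where $z^\flat>Z_{n+1}^\flat$. By \eqref{outside}, it lies in $B^4\times(t_1,T+1)$. Further,
\[
z^\flat(x,t+h_n)\le Z_{n+1}^\flat(x,t)+\delta_n<z^\flat(x,t)+\delta_n.
\]
By \eqref{BCloc}, $w(Jx,t)\le C\delta_n/h_n\le\ell^{1+\sigma}$ if $C_2$ is large. We next check that
\[
z\le z(Jx,t)+\ell^{2+\sigma}\qquad\text{in }\Co(Jx,t-\ell).
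\]
If $L=L_0$, this follows from Lemma \ref{L:cone}(i). If $L=L_\e$, then $\gamma|\nabla Z_n|\le\partial_tZ_n$ up to time $T+1$, by the same lemma. Since $\ell\ge A\e$, for $(x',t')\in\Co(x,t-\ell)$ we obtain
\[
z(x',t')\le Z_n(X(x'),t')+\delta_n\le Z_n(X(x),t)+\delta_n\le z(x,t)+\ell^{2+\sigma}.
\]

By Lemma \ref{L:cone}(iii), $z=0$ in $\Co(Jx,t-C_4\ell)$. Put $\ell'=2C_4\ell$, and choose $\ell_0$ so that $\ell'\le\min\{t_1,d\}/4$. Then $w(Jx,t-\ell')=0$. By \eqref{har}, $w\le C\ell^{1+\sigma}$ on the set
\[
\{(x',t')\colon|x'-Jx|^2\le\ell'(t-t')\le\ell'^2\}.
\]
On this set also $z\le C\ell^{2+\sigma}$, by \eqref{BCloc} and because $z(\cdot,t-C\ell)=0$ in $B_{\ell'}(Jx)$.

After rescaling by $\ell'$, the functions $z$ and $Z_{n+1}$ thus satisfy the hypotheses of Proposition \ref{P:acp}, with $M$ independent of $n$, $\e$, $C_3$ and $A$. For large $A$ the proposition yields
\[
z^\flat\le Z_{n+1}^\flat+C\ell^{2+\sigma}(\e/\ell)^{1+\theta}.
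\]
This fixes $C_3$ and proves \eqref{ind} for $n+1$.

\emph{Step 2: conclusion.} At the last step, $\delta_n\le C\e^{2+\sigma}$. Since $\Upsilon$ vanishes in $B^1\times[0,T]$, \eqref{total} and \eqref{ind} give
\[
z^\flat(x_*,t)\le z'^{\,\flat}(x_*,t+C\omega)+C\e^{2+\sigma}\qquad\text{for }t\le T-1.
\]
By Lemma \ref{L:cone}(i), $z_0(X(x_*),t)$ lies between $z_0(x_*,t-C\e)$ and $z_0(x_*,t+C\e)$. Using both choices of $(L,L')$, we obtain \eqref{sand}. As $d$ is arbitrary, \eqref{sand} holds throughout $B^8\times[0,T]$, with a larger constant.

Let $t\le T$. If $t+C\omega\le\tau_0(x_*)$, then $z_0(\cdot,\cdot+C\omega)=0$ in $\Co(x_*,t)$ by Lemma \ref{L:cone}(i). Hence $z_\e\le C\e^{2+\sigma}$ there, and Lemma \ref{L:cone}(ii) gives $\tau_\e(x_*)\ge t-C\e$. Conversely, if $t\le\tau_\e(x_*)$, then $z_0(x_*,t-C\omega)\le C\e^{2+\sigma}$. The same two assertions of Lemma \ref{L:cone} give $\tau_0(x_*)\ge t-C\omega-C\e$. This proves \eqref{main}. \qed

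\subsection{Proof of Corollary \ref{C:rand}}
We use \cite[Corollary 1]{GO}, which does not require symmetry. It states, in particular, that the correctors $(\phi,\Sigma)$ of $a$, in the gauge used for \eqref{sup} and after subtracting constants, satisfy
\[
\|(\phi,\Sigma)\|_{L^2(B_4(x))}\le\mathcal X_x\log^{1/2}(2+|x|),\qquad\sup_x\mathbb E\exp(\mathcal X_x/C)\le C.
\]
The same holds for the transposed field. By the Borel--Cantelli lemma and \eqref{sup}, almost surely $|(\phi,\Sigma)|\le C\log^{3/2}r$ in $B_r$ for all large $r$. Hence, for small $\e$, the field $a(\cdot/\e)$ has correctors of size $C\e\log^{3/2}(1/\e)$ in $B_R$. Apply Theorem \ref{T:gen}. \qed

\subsection{Proof of Corollary \ref{C:pres}}
Let $(x,t)\in\K$ and $\ell=u_0(x,t)^{m-1}$, and let $A$ be large. If $\ell\le A\omega$, then \eqref{sand} and Lipschitz continuity give $\Delta_\omega z_\e(x,t)\le C\omega^{2+\sigma}$. By \eqref{BC}, $u_\e(x,t)^{m-1}\le C\omega$, as required.

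If $\ell>A\omega$, rescale by $\ell$. In a cylinder of fixed size around the point, we then have $1/2\le w_0\le2$. There $z_0\le C$ by Lemma \ref{L:cone}(i) and (iii). In a smaller cylinder, \eqref{sand} gives $|z_\e-z_0|\le C\omega/\ell\le C/A$. By \eqref{BC}, $1/4\le w_\e\le4$ in a still smaller one. With $S$ from Lemma \ref{L:first}, the function $D=z_\e-Sz_0$ solves
\[
bD_t-L_\e D=f:=w_0^{1/m}-(Sw_0)^{1/m},\qquad b=\frac{w_\e^{1/m}-(Sw_0)^{1/m}}{w_\e-Sw_0}.
\]
The function $b$ is uniformly positive and H\"older continuous. Since $z_0$ is smooth in this cylinder, $|D|+|f|+|f_t|\le C\omega/\ell$. Lemma \ref{L:dt} gives $|w_\e-w_0|\le C\omega/\ell$ at the center. Scaling back proves the assertion. \qed

\section{Proof of Theorem \ref{T:opt}}\label{S:opt}

Let $u_0$ be a Barenblatt solution for $L_0$, started at a positive time \cite{Vaz}. Outside $\supp u^0$, the function $\tau_0$ is smooth, and its level sets are ellipsoids.

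\subsection{Symmetric coefficients}
Let $a=\mu I$ on the balls $B_{1/8}(j)$, $j\in\Z^N$, and $a=I$ elsewhere. The number $\mu>0$ is small. Choose $u_0$ and $x_*\notin\supp u^0$ such that $e:=\nabla\tau_0(x_*)$ is a unit vector. Suppose that $|\tau_\e-\tau_0|\le\e$ in a fixed ball around $x_*$, for some very small $\e$. Rescale by $\e$ around the center of an inclusion nearest to $x_*$, and translate time. We obtain a solution $u$ for the field $a$ whose arrival time satisfies $|\tau(x)-x\cdot e|\le2$ in $B_{20}$.

We claim that $u\le C$ on $\partial B_{1/4}\times[-3,3]$, with $C$ independent of $\mu$. Every point of $\partial B_{1/4}$ can be joined to a point $x'\in B_{20}$ with $x'\cdot e\ge7$ by a chain of at most $C$ balls of radius $1/100$, whose fourfold enlargements avoid the inclusions. On these balls the equation does not involve $\mu$. If $u$ were large at the first point, \eqref{har0} would give $\tau(x')\le4$. But $\tau(x')\ge5$.

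Since $u(\cdot,-3)=0$ in $B_{1/4}$, the maximum principle gives $u\le C$ in $B_{1/4}\times[-3,3]$. In $B_{1/8}$, the function $u(x,t/\mu)$ solves the equation with $L=\Delta$ on a time interval of length $6\mu$. For small $\mu$, Lemma \ref{L:core}(ii) gives $u(0,3)=0$. This contradicts $\tau(0)\le2$ and proves (i).

\subsection{Non-symmetric coefficients}
Let $\chi(y_1)=\cos2\pi y_1+\cos4\pi y_1$, and take the shear
\[
a=I+\chi'(y_1)(e_2\otimes e_1-e_1\otimes e_2).
\]
For $\xi=e_2$ we have $\Phi^1=\chi$ and $q^1=(1+\chi'^2)e_2$. Further, $q^2=\vartheta e_1+(\chi'\vartheta+\chi'^2\chi+\chi)e_2$, where $\vartheta=\partial_1\Phi^2-\chi'\chi$ satisfies $\vartheta'=\langle\chi'^2\rangle-\chi'^2$. Integration by parts gives
\[
\mathfrak b(e_2)=2\langle\chi\chi'^2\rangle=6\pi^2>0.
\]

Choose $x_*\notin\supp u^0$ such that $-\nabla\tau_0(x_*)$ is a positive multiple of $e_2$. For $x$ near $x_*$ and small $\delta>0$, we have $z_0(x,\tau_0(x)+\delta)=\delta^{2+\sigma}g(x,\delta)$, with $g$ smooth and positive up to $\delta=0$. Therefore
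\begin{equation}\label{cubic}
(\mathfrak b(\partial)z_0)(x,\tau_0(x)+\delta)\ge c\,\delta^{\sigma-1}.
\end{equation}
For a small $\kappa>0$, define $\delta=\delta(x,t)>0$ and $W$ by
\[
\delta+\kappa\e\log\delta=t-\tau_0(x),\qquad W(x,t)=z_0(x,\tau_0(x)+\delta).
\]
We work in $\mathcal U=\{|x-x_*|<r,\ \delta>A\e,\ t\le\tau_0(x_*)\}$, with $r$ small and $A$ large. There $\delta\le Cr$.

As a function of $t-\tau_0(x)$, $\delta$ has first derivative $1+O(\kappa\e/\delta)$ and $j$-th derivative $O(\kappa\e\delta^{-j})$ for $j\ge2$. Hence each derivative of $W$ of order $j\le5$ is $O(\delta^{2+\sigma-j})$. It differs by $O(\kappa\e\delta^{1+\sigma-j})$ from the same derivative of $z_0$, evaluated at $(x,\tau_0(x)+\delta)$. Since $a$ is smooth, the cell equations give
\[
L_\e W^\#=L_0W+\phi\cdot\nabla L_0W+\e\,\mathfrak b(\partial)W+O\bigl(\e^2|\nabla^4W|+\e^3|\nabla^5W|\bigr).
\]
Put $E=\kappa\e\delta^{\sigma-1}+\e^2\delta^{\sigma-2}$. Evaluating $u_0$ and $z_0$ at the shifted point, we obtain
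\begin{align*}
L_\e W^\#&=u_0+\phi\cdot\nabla u_0+\e\,\mathfrak b(\partial)z_0+O(E),\\
(\partial_tW^\#)^{1/m}&=u_0+\phi\cdot\nabla u_0+O(E).
\end{align*}
By \eqref{cubic}, $W^\#$ is a subsolution in $\mathcal U$ if $\kappa$ is small and $A$ is large.

Choose $C_1$ so that $V=W^\#-C_1\e^{2+\sigma}$ is nonpositive where $\delta=A\e$. Since $\delta^{1+\sigma}|\log\delta|$ is bounded, $V\le z_0+C\e$ in $\mathcal U$. By Lemma \ref{L:glob}, $V\le z_\e+C\e$. Compare $V$ with the supersolution \eqref{locsup} for $L'=L_\e$, $d=r/4$, $T=\tau_0(x_*)$ and $\pi=C\e$. Lemma \ref{L:comp} gives
\[
V(x_*,t)\le z_\e(x_*,(1+C\e)t)\qquad\text{for }(x_*,t)\in\mathcal U.
\]
The left-hand side is positive when $\delta=A'\e$, for a large constant $A'>A$. This happens at the time $t=\tau_0(x_*)+A'\e+\kappa\e\log(A'\e)$, which is less than $\tau_0(x_*)$ for small $\e$. Consequently
\[
\tau_\e(x_*)\le\tau_0(x_*)-\kappa\e\log(1/\e)+C\e,
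\]
which proves (ii). \qed

\end{document}
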